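\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{standing}[equation]{Standing assumptions}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lie}[1]{\mathfrak{#1}}
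\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}\ }
\newcommand{\case}[2]{\medskip\noindent\emph{Case #1. #2}\ }

\begin{document}

\title[Tessellations of homogeneous spaces]{Tessellations of homogeneous spaces\\ of products of groups of real rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a product of any number of simple Lie groups of real rank one. We find all of the closed, connected subgroups $H$ of $G$, reductive or not, for which $G/H$ has a tessellation (a compact Clifford--Klein form). There is a tessellation exactly when some product $G_I$ of simple factors acts properly and cocompactly on $G/H$. In particular, T.~Kobayashi's conjecture on standard quotients is true for $G$, and remains true when $H$ is not reductive. A.~Iozzi and D.~Witte had treated the case of two factors.

We also show that a crystallographic group with no infinite solvable normal subgroup projects to a cocompact lattice in such a $G_I$. Finally, we answer a question of Iozzi and Witte, by exhibiting a space $G/H$ that has no tessellation, although $G^\circ/H^\circ$ has one. In this example, $G^\circ=\Spin(4,4)$.

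The classification comes from a mod~$2$ intersection number, which we expand as a sum of $2^r$ terms, where $r$ is the number of factors. Any nonzero term determines the structure of $H$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{defn}[\cite{IW}]
Let $H$ be a closed subgroup of a Lie group $G$. A \emph{crystallographic group} for $G/H$ is a discrete subgroup of $G$ whose action on $G/H$ is properly discontinuous and cocompact. When one exists, $G/H$ is said to have a \emph{tessellation}.
\end{defn}

Two problems arise for a given semisimple group $G$. The first is to list the closed, connected subgroups $H$ for which $G/H$ has a tessellation. The second is to describe the crystallographic groups.

For reductive $H$, T.~Kobayashi \cite{Kb4} conjectured that a tessellation exists only if some reductive subgroup of $G$ acts properly and cocompactly on $G/H$. Many obstructions are now known; see \cite{Ben, Kb1, Tho}, and the recent work of F.~Kassel and N.~Tholozan \cite{KT}, of Kassel, Y.~Morita and Tholozan \cite{KMT}, and of K.~Li and J.~M.~Riestenberg \cite{LR}. Much less is known when $H$ is allowed to be arbitrary. H.~Oh and D.~Witte \cite{OW} studied $\SO(2,n)$ and $\SL(3,\R)$. A.~Iozzi and Witte \cite{IW} added $\SU(2,n)$, the other two groups of type $\SL(3)$, and the product of two groups of real rank one. All of these have real rank two, and this is essential to the method: the Weyl chamber is a sector in a plane, and a connected set that reaches both walls must separate it.

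In this paper, we solve the first problem for a class of groups of arbitrarily large real rank, with no restriction on $H$ or on its corank.

\begin{standing}\label{standing}
Except in Theorems~\ref{triality} and~\ref{sharp} and in Section~\ref{DisconnSect}, we assume
$$G=G_1\times\cdots\times G_r,$$
where each $G_i$ is a connected, linear, almost simple Lie group of real rank one.
\end{standing}

\begin{notation}
Fix Iwasawa decompositions $G_i=K_iA_iN_i$. Let $B_i=A_iN_i$, and let $d_i=\dim B_i\ge2$. For $J\subset\{1,\dots,r\}$:
\begin{itemize}
\item $G_J$, $K_J$, $A_J$, $N_J$ and $B_J$ are the products of the corresponding groups over $j\in J$, and the subscript is omitted if $J=\{1,\dots,r\}$;
\item $\pr_J\colon G\to G_J$ is the projection; and
\item $I$ always denotes the complement of $J$.
\end{itemize}
\end{notation}

\begin{eg}\label{graph}
Let $\sigma\colon B_J\to B_I$ be a continuous homomorphism, and let $H$ be its graph. Every element of $G$ is uniquely a product $gkh$, with $g\in G_I$, $k\in K_J$ and $h\in H$. Thus $G/H\cong G_I\times K_J$, and $G_I$ acts properly and cocompactly. Since $G_I$ has a cocompact lattice \cite{Bor}, the space $G/H$ has a tessellation. These subgroups occur in continuous families, and most of them are not cocompact in any reductive subgroup.
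\end{eg}

Our main theorem says that there are no other examples. It is enough to consider subgroups of $B=AN$ (see~\ref{reduce}).

\begin{thm}\label{main}
Let $H$ be a closed, connected subgroup of $B$. The space $G/H$ has a tessellation if and only if there is a subset $J$ of $\{1,\dots,r\}$, such that $\pr_J\colon H\to B_J$ is an isomorphism.
\end{thm}

\begin{cor}\label{standard}
Let $H$ be any closed, connected subgroup of $G$. Then $G/H$ has a tessellation if and only if $G_I$ acts properly and cocompactly on $G/H$, for some $I$. In particular, Kobayashi's conjecture is true for $G$.
\end{cor}

For $r=2$, Theorem~\ref{main} is the result of \cite[\S9.4]{IW}. For larger $r$, there are many subgroups that have the dimension of some $B_J$, but are not graphs.

\begin{eg}
Let $G=\SL(2,\R)^4$, and let $H$ consist of the $4$-tuples of matrices
$\left(\begin{smallmatrix}a&x_i\\0&1/a\end{smallmatrix}\right)$
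with a common value of $a>0$ and with $x_1+x_2+x_3+x_4=0$. Then $\dim H=4$, but $H$ does not project onto $B_J$ for any two-element set $J$. So $G/H$ has no tessellation.
\end{eg}

Our second result concerns the crystallographic groups themselves.

\begin{thm}\label{groups}
Let $\Gamma$ be a crystallographic group for $G/H$, where $H$ is a closed, connected subgroup of $B$. Assume $\Gamma$ has no infinite solvable normal subgroup {\upshape(}for example, assume $\Gamma$ is Zariski dense{\upshape)}. Then the set $J$ in Theorem~\ref{main} can be chosen so that $\pr_I$ maps $\Gamma$, with finite kernel, onto a cocompact lattice in $G_I$.
\end{thm}

The model for this is the theorem of R.~Kulkarni and F.~Raymond \cite{KR} on closed anti-de~Sitter $3$-manifolds, in which $G=\SL(2,\R)^2$ and $H$ is the diagonal. It was extended to the diagonal in the square of any group of real rank one by Kobayashi \cite{Kb2} and Kassel \cite{Kas}. In all of those cases, $H$ is reductive and has corank one.

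Iozzi and Witte \cite[\S2.4]{IW} asked whether it can happen, for a linear, semisimple group $G$ with finitely many components, that $G^\circ/H^\circ$ has a tessellation and $G/H$ does not. It can, even if $G^\circ$ is almost simple.

\begin{thm}\label{triality}
Let $G=\Spin(4,4)\rtimes\langle\tau\rangle$, where $\tau$ is the triality automorphism, and let $H=\Spin(4,3)$. Then $G^\circ/H$ has a tessellation, but $G/H$ does not.
\end{thm}

\begin{rem}
We do not solve the existence problem for connected simple groups of higher real rank. In particular, we obtain no new case of Kobayashi's conjecture on the pseudo-Riemannian space forms. We also do not know whether the assumption on normal subgroups in Theorem~\ref{groups} holds automatically.
\end{rem}

Here is the idea of the proof of Theorem~\ref{main}. A crystallographic group provides a submanifold $Y$ of the symmetric space that stays near an orbit of the group, and meets an orbit of $H$ in a single point. Proper discontinuity depends only on distances in the factors, so, in each factor, we are free to move directions. We use this freedom to write the intersection number as a sum over subsets $J$, and then to show that the term of $J$ vanishes unless $H$ is a graph over $B_J$. The use of intersection numbers is in the spirit of the cohomological methods of \cite{Kb1, Tho, KMT}, but it does not require an invariant volume form, or a maximal compact subgroup of $H$. Theorems~\ref{groups} and~\ref{triality} also use the Sharpness Theorem of Kassel and Tholozan (see~\ref{sharp}); Theorem~\ref{main} does not.

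\section{Preliminaries}

\subsection{The Cartan projection}

\begin{notation}
Let $X_i=G_i/K_i$, with base point $o_i$ and tangent space $\Lie p_i\cong\R^{d_i}$.
\begin{itemize}
\item For $g\in G$, let $u_i(g)\in\Lie p_i$ be the inverse image of $go_i$ under the Riemannian exponential map. The map $u=(u_1,\dots,u_r)$ restricts to a diffeomorphism from $B$ onto $\prod_i\Lie p_i$.
\item Let $\mu_i(g)=|u_i(g)|=\dist(o_i,go_i)$. Then $\mu=(\mu_1,\dots,\mu_r)$ is the Cartan projection.
\item Let $e_i$ be the unit vector in the Lie algebra of $A_i$, such that the ray $\exp(te_i)o_i$, $t\ge0$, ends at the point of $\partial X_i$ fixed by $N_i$.
\item Write $b\in B$ as $n(b)\exp\bigl(\sum_i\chi_i(b)e_i\bigr)$, with $n(b)\in N$. Each $\chi_i$ is a homomorphism.
\end{itemize}
We write $\mu_J=(\mu_j)_{j\in J}$, and similarly for $\chi_J$ and $n_J$.
\end{notation}

Multiplying $g$ on either side by an element of a compact set changes $\mu(g)$ by a bounded amount. By the criterion of Y.~Benoist \cite{Ben} and Kobayashi \cite{Kb3}, a discrete subgroup $\Gamma$ acts properly discontinuously on $G/H$ if and only if
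\begin{equation}\label{criterion}
\{\,(\gamma,h)\in\Gamma\times H : |\mu(\gamma)-\mu(h)|\le c\,\}\ \text{ is compact, for every $c>0$.}
\end{equation}
For cocompact actions, this has the following quantitative form.

\begin{thm}[Kassel--Tholozan {\cite[Thm.~1.5]{KT}}]\label{sharp}
Let $G$ be a connected, linear, reductive Lie group, let $H$ be a closed subgroup, and let $\Gamma$ be a crystallographic group for $G/H$. Then $\Gamma$ is finitely generated, and there exist $c,c'>0$, such that
$$\dist\bigl(\mu(\gamma),\mu(H)\bigr)\ge c|\gamma|-c'\quad\text{for all $\gamma\in\Gamma$,}$$
where $|\gamma|$ is the word length.
\end{thm}

Since $|\mu(\gamma)|=O(|\gamma|)$, the same is true with $|\mu(\gamma)|$ in the place of $|\gamma|$.

\subsection{Subgroups of $AN$}

The exponential map of $B$ is a diffeomorphism. So every connected subgroup of $B$ is closed, contractible and torsion free, and an intersection of connected subgroups is connected.

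\begin{lem}[{\cite[\S3.1]{IW}}]\label{reduce}
For any closed, connected subgroup $H$ of $G$, there exist a connected subgroup $H'$, conjugate to a subgroup of $B$, and a compact subgroup $C$, such that $CH=CH'$ is a subgroup of $G$.
\end{lem}

A closed subgroup of $G$ acts properly and cocompactly on $G/H$ if and only if it does so on $G/H'$. Thus, Corollary~\ref{standard} follows from Theorem~\ref{main} and Example~\ref{graph}.

\subsection{The degree mod $2$}

All cohomology has coefficients in $\Z/2$. Let $P$ be a manifold of dimension $d$, and let $F\colon P\to\R^d$ be continuous, with $F^{-1}(0)$ contained in a compact set $Z$. The generator of $H^d(\R^d,\R^d\smallsetminus0)$ pulls back to $H^d(P,P\smallsetminus Z)$. Its value on the fundamental class is $\deg F\in\Z/2$. We use the following standard properties.
\begin{enumerate}
\item[(D1)] If $F$ has no zeros, then $\deg F=0$.
\item[(D2)] The degree is constant along a homotopy whose zeros all lie in one compact subset of $P$. It is also unchanged by composing $F$ with a linear isomorphism.
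\item[(D3)] If $F=(F',F'')$, where $F''$ is a smooth submersion, then $\deg F$ is the degree of the restriction of $F'$ to $(F'')^{-1}(0)$.
\item[(D4)] If $F$ is smooth, and $W$ is a relatively compact neighborhood of $Z$, then $\deg F$ is the parity of the number of preimages in $W$ of any sufficiently small regular value.
\end{enumerate}

\begin{lem}\label{even}
If $F$ is invariant under a smooth involution of $P$ whose fixed set has dimension less than $d$, then $\deg F=0$.
\end{lem}

\begin{proof}
Approximate $F$ by a smooth map, and average over the involution. By Sard's Theorem, there are arbitrarily small regular values that are not in the image of the fixed set. In an invariant neighborhood $W$, the preimages of such a value come in pairs.
\end{proof}

\section{The intersection number of a tessellation}\label{DegreeSect}

\begin{standing}
Until the end of Section~\ref{GroupsSect}, $H$ is a closed, connected subgroup of $B$, and $\Gamma$ is a crystallographic group for $G/H$.
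\end{standing}

\subsection{A cross-section near $\Gamma$}

\begin{lem}\label{section}
There exist a closed, smooth submanifold $Y$ of $B$, and a compact subset $C$ of $G$, such that $Y\subset\Gamma C$, and multiplication $Y\times H\to B$ is a diffeomorphism.
\end{lem}

\begin{proof}
Because $H$ is torsion free, $\Gamma$ acts freely on $G/H$. So $\Gamma\backslash G\to\Gamma\backslash G/H$ is a principal $H$-bundle over a compact manifold. The fiber is contractible, so there is a smooth section. Its image is compact. Hence, the preimage $\Sigma$ of this image in $G$ is a smooth cross-section for $G\to G/H$, and is contained in $\Gamma C$, for some compact set $C$. Since $B$ is a union of cosets of $H$, we may let $Y=\Sigma\cap B$.
\end{proof}

From \eqref{criterion}, we see that
\begin{equation}\label{proper}
\{\,(y,h)\in Y\times H : |\mu(y)-\mu(h)|\le c\,\}\ \text{ is compact, for every $c>0$.}
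\end{equation}
The manifold $P=Y\times H$ has dimension $\sum_i d_i$. Define
$$F\colon P\to\textstyle\prod_i\Lie p_i\quad\text{by}\quad F(y,h)=u(y)-u(h).$$
The submanifolds $Y$ and $H$ of $B$ meet in exactly one point, and they are transverse there. Therefore
\begin{equation}\label{deg1}
\deg F=1.
\end{equation}

\subsection{Expansion of the intersection number}

\begin{defn}
For $J\subset\{1,\dots,r\}$, let $F_J\colon P\to\prod_i\Lie p_i$ be the map whose $i$th component is
$$\begin{cases}
u_i(h)-\mu_i(y)\,e_i&\text{if $i\in J$,}\\
u_i(y)-\mu_i(h)\,e_i&\text{if $i\in I$.}
\end{cases}$$
\end{defn}

Thus, at a zero of $F_J$, we have $\mu(y)=\mu(h)$. In addition, $h$ has a prescribed direction in the factors of $J$, and $y$ has a prescribed direction in the others. By \eqref{proper}, the zero set is compact.

\begin{prop}\label{expand}
We have $\deg F=\sum_J\deg F_J$. Hence, $\deg F_J=1$ for some $J$.
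\end{prop}

\begin{proof}
Fix $i$, and let $Q=\{\,(v,w)\in\Lie p_i\times\Lie p_i:|v|=|w|\,\}$. Each of the maps
$$\psi^0(v,w)=v-w,\qquad\psi^1(v,w)=w-|v|e_i,\qquad\psi^2(v,w)=v-|w|e_i$$
is nonzero off $Q$. So $\psi^k$ pulls the generator of $H^{d_i}(\Lie p_i,\Lie p_i\smallsetminus0)$ back to a class
$$\theta^k\in H^{d_i}\bigl(\Lie p_i^2,\Lie p_i^2\smallsetminus Q\bigr)\cong H^{d_i-1}\bigl(\Lie p_i^2\smallsetminus Q\bigr).$$
(The isomorphism uses $d_i\ge2$.) The complement of $Q$ deformation retracts to the union of the two unit spheres
$$S'=\{\,w=0,\ |v|=1\,\}\quad\text{and}\quad S''=\{\,v=0,\ |w|=1\,\}.$$
On $S'$, the maps $\psi^0,\psi^1,\psi^2$ are $v$, $-e_i$, $v$. On $S''$, they are $-w$, $w$, $-e_i$. Therefore $\theta^0=\theta^1+\theta^2$.

Pull these classes back to $P$ by $(y,h)\mapsto\bigl(u_i(y),u_i(h)\bigr)$. We obtain classes $\theta_i^k\in H^{d_i}(P,P\smallsetminus Z_i)$, where $Z_i=\{\mu_i(y)=\mu_i(h)\}$. The set $Z=\bigcap_iZ_i$ is compact, and, in $H^*(P,P\smallsetminus Z)$, we have
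$$\prod_i\theta_i^0=\sum_J\ \prod_{j\in J}\theta_j^1\ \prod_{i\in I}\theta_i^2 .$$
The left side is the class that defines $\deg F$, and the term of $J$ is the class that defines $\deg F_J$. The last assertion now follows from \eqref{deg1}.
\end{proof}

\begin{lem}\label{move}
The degree of $F_J$ is unchanged if:
\begin{enumerate}
\item $h$ is replaced by $ghg'$ in its definition, for fixed $g,g'\in B$; and
\item some of the vectors $e_j$ are replaced by $-e_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Join $g$ and $g'$ to the identity by paths in $B$, and join $e_j$ to $-e_j$ by a path of unit vectors. At any zero of the resulting homotopy, $|\mu(y)-\mu(h)|$ is bounded by a constant. So \eqref{proper} and (D2) apply.
\end{proof}

\section{Homogeneous spaces that have tessellations}\label{MainSect}

Fix $J$, such that $\deg F_J=1$. We show that $\pr_J\colon H\to B_J$ is surjective (see~\ref{onto}) and injective (see~\ref{into}). Together with Example~\ref{graph}, this proves Theorem~\ref{main}.

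\subsection{Surjectivity}

\begin{prop}\label{onto}
We have $\pr_J(H)=B_J$.
\end{prop}

\begin{proof}
By Lemma~\ref{move} and (D1), for all $g,g'\in B$, and all signs $\epsilon_j=\pm1$, there is some $h\in H$, such that
\begin{equation}\label{hit}
\pr_J(ghg')\in A_J\quad\text{and}\quad\epsilon_j\,\chi_j(ghg')\ge0\ \text{ for all $j\in J$.}
\end{equation}

\step1{We have $\chi_J(H)=\R^J$.}
If not, then some nonzero linear combination $\lambda=\sum_{j\in J}c_j\chi_j$ vanishes on $H$. Choose the signs so that $\epsilon_jc_j\ge0$, choose $g$ with $\lambda(g)<0$, and let $g'$ be the identity. Then $\lambda(gh)<0$ for all $h\in H$. This contradicts \eqref{hit}.

\step2{A conjugate of $\pr_J(H)$ contains $A_J$.}
By Step~1, the Lie algebra of $\pr_J(H)$ has an element whose projection $x$ to $\Lie a_J$ is regular. That element is conjugate to $x$ under $N_J$. So there exists $n_0\in N_J$, such that the Lie algebra $\Lie l$ of $n_0^{-1}\pr_J(H)\,n_0$ contains $x$. The operator $\ad x$ preserves $\Lie l$, vanishes on $\Lie a_J$, and is invertible on $\Lie n_J$. Hence $\Lie l=(\Lie l\cap\Lie a_J)\oplus(\Lie l\cap\Lie n_J)$. By Step~1, the first summand is $\Lie a_J$. Thus
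$$n_0^{-1}\pr_J(H)\,n_0=N'A_J,\quad\text{for some subgroup $N'$ of $N_J$.}$$

\step3{We have $N'=N_J$.}
Suppose $n\in N_J\smallsetminus N'$. Let $g=nn_0^{-1}$ and $g'=n_0$. Then $\pr_J(gHg')=nN'A_J$ is disjoint from $A_J$. This contradicts \eqref{hit}.
\end{proof}

\subsection{Reduction to the preimage of $A_J$}

\begin{notation}
Let $H_I=H\cap G_I$, and let $H'=\{\,h\in H:\pr_J(h)\in A_J\,\}$. Both are connected subgroups of $B$. For any continuous function $m\colon H'\to[0,\infty)^I$, define
$$\Phi_m\colon Y\times H'\to\R^J\times\textstyle\prod_{i\in I}\Lie p_i$$
by
$$\Phi_m(y,h)=\Bigl(\chi_J(h)-\mu_J(y),\ \bigl(u_i(y)-m_i(h)\,e_i\bigr)_{i\in I}\Bigr).$$
\end{notation}

Note that, at any zero of $\Phi_m$, we have
\begin{equation}\label{zeros}
\chi_J(h)=\mu_J(h)=\mu_J(y)\quad\text{and}\quad m(h)=\mu_I(y).
\end{equation}

\begin{lem}\label{Phi}
For $m=\mu_I$, we have $\deg\Phi_m=1$.
\end{lem}

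\begin{proof}
For $j\in J$, the $j$th component of $F_J$ is
\begin{equation}\label{Psi}
\Psi\bigl(\pr_j(h)\bigr)-\Psi\bigl(\exp(\mu_j(y)e_j)\bigr),
\end{equation}
where $\Psi=u_j$ is a diffeomorphism from $B_j$ onto a vector space. The zero set of \eqref{Psi} is the same for every choice of diffeomorphism $\Psi$, and any diffeomorphism of $\R^{d_j}$ is isotopic to a linear map. So, by (D2), we may use $\Psi(b)=\bigl(\log n_j(b),\chi_j(b)\bigr)$ instead. Then \eqref{Psi} becomes
$$\bigl(\log n_j(h),\ \chi_j(h)-\mu_j(y)\bigr).$$
By Proposition~\ref{onto}, the map $h\mapsto\log n_J(h)$ is a submersion on $H$. Its zero set is $H'$. Now apply (D3).
\end{proof}

\subsection{Injectivity}

\begin{prop}\label{into}
The group $H_I$ is trivial.
\end{prop}

\begin{proof}
Suppose not. We will deform $m=\mu_I$, keeping the zeros of $\Phi_m$ in a compact set, to a function for which $\deg\Phi_m=0$. This contradicts Lemma~\ref{Phi}.

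\case1{Assume $H_I\cap N$ is nontrivial.}
Choose a nontrivial one-parameter subgroup $\exp(\R x)$ of $H_I\cap N$. For $s\ge0$, $h\in H'$ and $i\in I$, let
$$m_i^s(h)=\max_{|t|\le s}\mu_i\bigl(h\exp(tx)\bigr).$$
This is continuous in $(s,h)$, and $m^0=\mu_I$.

We claim there is a constant $c$, independent of $s$ and $h$, for which some $t\in[-s,s]$ satisfies
\begin{equation}\label{simult}
\mu_i\bigl(h\exp(tx)\bigr)\ge m_i^s(h)-c\quad\text{for all $i\in I$ simultaneously.}
\end{equation}
Indeed, let $\|\cdot\|_i$ be the Hilbert--Schmidt norm on the endomorphisms of $\Lie g_i$. There is some $c_i>0$, such that $\log\|\Ad g\|_i^2=c_i\mu_i(g)+O(1)$ for $g\in G$. Since $x$ is nilpotent, the function
$$p_i(t)=\bigl\|\Ad\bigl(h\exp(tx)\bigr)\bigr\|_i^2$$
is a polynomial whose degree has a bound depending only on $G$. Hence, there is some $\delta>0$, depending only on $G$, such that the inequality $p_i(t)\ge\delta\max_{[-s,s]}p_i$ fails on at most the fraction $1/(2r)$ of $[-s,s]$. So some $t$ satisfies all of these inequalities, which proves the claim.

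Now suppose $\Phi_{m^s}(y,h)=0$. Choose $t$ as in \eqref{simult}, and let $h'=h\exp(tx)\in H$. We have $\mu_J(h')=\mu_J(h)$, so \eqref{zeros} and \eqref{simult} show that $|\mu(y)-\mu(h')|$ is bounded by a constant. By \eqref{proper}, the point $y$ lies in a fixed compact set. Then, by \eqref{zeros}, the entire segment $h\exp\bigl([-s,s]x\bigr)$ lies in a fixed compact set. Therefore both $h$ and $s$ are bounded. So the zeros of the homotopy lie in a compact set, and there are no zeros when $s$ is large. Hence the degree is $0$.

\case2{Assume $H_I\cap N$ is trivial.}

\step{2.1}{The structure of $H$.}
The groups $[H,H_I]$ and $[H',H']$ are contained in $H_I\cap N$. So $H_I$ is central in $H$, and $H'$ is a vector group. Write $H'=\widetilde A\times H_I$, where $\widetilde A$ maps isomorphically onto $A_J$.

Let $U=[H,H]\subset N$. Then $\pr_J$ is injective on $U$, and maps it onto $[B_J,B_J]=N_J$. It also maps $[H,U]$ onto $[B_J,N_J]=N_J$. Therefore $[H,U]=U$.

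The centralizer in $B_i$ of a nontrivial element is nilpotent, because it is either conjugate to $A_i$ or contained in $N_i$. So, if $\pr_i(H_I)$ is nontrivial, then $\pr_i(H)$ is nilpotent. Since $[H,U]=U$, we conclude that
\begin{equation}\label{either}
\text{for each $i\in I$, either $\pr_i(H_I)$ is trivial, or $\pr_i(U)$ is trivial.}
\end{equation}

\step{2.2}{The homotopy.}
Fix $n\in U$, such that $\pr_j(n)$ is nontrivial for every $j\in J$. For $h=az\in\widetilde A\times H_I$, and $1/2\le\theta\le1$, let
$$h_\theta=a^\theta\,n\,a^{\theta-1}z\in H\quad\text{and}\quad m^\theta(h)=\mu_I(h_\theta).$$
Because $h_1=hn$, the function $m^1$ is within a bounded distance of $\mu_I$. By \eqref{proper} and \eqref{zeros}, the straight-line homotopy from $\mu_I$ to $m^1$ has its zeros in a compact set.

Suppose $\Phi_{m^\theta}(y,h)=0$. For $j\in J$, let $T=\chi_j(a)=\mu_j(y)\ge0$. Then $\mu_j(h_\theta)$ is the distance between the two points
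$$\exp(-\theta Te_j)\,o_j\quad\text{and}\quad n\exp\bigl(-(1-\theta)Te_j\bigr)\,o_j .$$
They lie on the fixed geodesic rays $\exp(-te_j)o_j$ and $n\exp(-te_j)o_j$, $t\ge0$. These rays have different endpoints, since $N_j$ acts freely on the complement of its fixed point in $\partial X_j$. Because $X_j$ is Gromov hyperbolic, it follows that
$$\mu_j(h_\theta)=\theta T+(1-\theta)T+O(1)=\mu_j(y)+O(1).$$
Also, $\mu_I(h_\theta)=\mu_I(y)$, by \eqref{zeros}. So \eqref{proper} implies that $y$ and $h_\theta$ lie in fixed compact sets. Then $a$ is bounded, because $\chi_J(a)=\mu_J(y)$, and so $z$ is bounded too. Thus, the zeros of this homotopy also lie in a compact set.

\step{2.3}{The end of the homotopy has degree $0$.}
We have $h_{1/2}=(a^{1/2}na^{-1/2})\,z$, and the first factor is in $U$. By \eqref{either}, for each $i\in I$, either $m_i^{1/2}(az)$ does not depend on $z$, or it is equal to $\mu_i(z)=\mu_i(z^{-1})$. So $\Phi_{m^{1/2}}$ is invariant under the involution
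$$(y,az)\mapsto(y,az^{-1}).$$
The fixed set has codimension $\dim H_I>0$, so Lemma~\ref{even} applies.
\end{proof}

\section{Crystallographic groups}\label{GroupsSect}

In this section, we prove Theorem~\ref{groups}. We keep a set $J$ with $\deg F_J=1$, and we assume $\Gamma$ has no infinite solvable normal subgroup.

\begin{notation}
Let $\overline X_i=X_i\cup\partial X_i$. Let $D$ be the set of indices $i$, such that $\Gamma$ is nonelementary on $X_i$; that is, $\Gamma$ has no finite orbit in $\overline X_i$. For $g\in G$, let
$$\ell_i(g)=\lim_{k\to\infty}\mu_i(g^k)/k\quad\text{and}\quad\ell=(\ell_1,\dots,\ell_r).$$
\end{notation}

Neither the hypothesis nor the conclusion of the theorem is affected by passing to a normal subgroup of finite index. So we may assume, for each $i\notin D$, that $\Gamma$ fixes a point of $\overline X_i$. On $\Gamma$, the function $\ell_i$ is then either $0$ or the absolute value of a Busemann homomorphism. Letting $\Lambda=[\Gamma,\Gamma]$, we have
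\begin{equation}\label{ell0}
\ell_i(g)=0\quad\text{for all $g\in\Lambda$ and $i\notin D$.}
\end{equation}

\begin{lem}\label{Dproper}
The map $\pr_D\colon\Gamma\to G_D$ is proper.
\end{lem}

\begin{proof}
We have $\Gamma\subset L=G_D\times\prod_{i\notin D}Q_i$, where $Q_i$ is the stabilizer of a point of $\overline X_i$. The group $L$ has a closed, connected, solvable, normal subgroup $R$, such that $L/R$ is the product of $G_D$ with a compact group. Let $S$ be the identity component of the closure of the image of $\Gamma$ in $L/R$. By a theorem of L.~Auslander \cite[Thm.~8.24]{Rag}, $S$ is solvable.

If the projection of $S$ to some $G_i$, with $i\in D$, were unbounded, then it would fix exactly one or two points of $\partial X_i$. This finite set would be $\Gamma$-invariant, which is impossible. So $S$ is compact.

The elements of $\Gamma$ that map into $S$ form a solvable normal subgroup, so there are only finitely many of them. Since $S$ is open in the closure of the image, the map $\Gamma\to L/R$ is proper.
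\end{proof}

The next lemma is a rank-one version of a result of H.~Abels, G.~A.~Margulis and G.~A.~Soifer \cite{AMS}.

\begin{lem}\label{generic}
There exist a finite subset $E$ of $\Lambda$, and a constant $c$, such that, for all $g,g'\in G$:
\begin{enumerate}
\item some $\delta\in E$ satisfies $\mu_i(g\delta g')\ge\mu_i(g)+\mu_i(g')-c$ for all $i\in D$; and
\item some $\delta\in E$ satisfies $\ell_i(g\delta)\ge\mu_i(g)-c$ for all $i\in D$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\in D$, the group $\pr_i(\Gamma)$ contains a Schottky group, so $\Lambda$ is also nonelementary on $X_i$. A group is not a union of finitely many cosets of subgroups of infinite index \cite{Neu}. So, for any two points $(p_i)$ and $(q_i)$ of $\prod_{i\in D}\overline X_i$, there exists $\delta\in\Lambda$, such that $\delta p_i\ne q_i$ for all $i\in D$. By compactness, we can choose $\delta$ from a finite set $E$, so that the Gromov products $(\delta p_i\mid q_i)_{o_i}$ are uniformly bounded.

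Taking $p_i=g'o_i$ and $q_i=g^{-1}o_i$ yields (1). Taking $g'=g$ bounds the Gromov product of $fo_i$ and $f^{-1}o_i$, for $f=g\delta$. Then (2) follows from the standard inequality $\ell_i(f)\ge\mu_i(f)-2\,(fo_i\mid f^{-1}o_i)_{o_i}-O(1)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{groups}]
It suffices to show that $\pr_I\colon\Gamma\to G_I$ is proper. For then $\Gamma$ acts properly discontinuously on $G/B_J$. Since $\dim B_J=\dim H$, Kobayashi's Dimension Theorem (see \cite[\S4.1]{IW}) implies that this action is cocompact. So $\pr_I(\Gamma)$ is a cocompact lattice.

Suppose there is a sequence $\gamma_k\to\infty$ in $\Gamma$, such that $\mu_I(\gamma_k)$ is bounded.

\step1{Construction of a direction $v$.}
By Lemma~\ref{Dproper}, we have $|\mu_D(\gamma_k)|\to\infty$. Applying both parts of Lemma~\ref{generic}, choose $\delta_k,\delta_k'\in E$, such that $g_k=\gamma_k\delta_k\gamma_k^{-1}\delta_k'$ satisfies
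$$\ell_i(g_k)\ge2\mu_i(\gamma_k)-2c\quad\text{for all $i\in D$.}$$
Then $g_k\in\Lambda$ and $|\ell(g_k)|\to\infty$, but $\ell_I(g_k)$ is bounded. After passing to a subsequence, $\ell(g_k)/|\ell(g_k)|$ converges to a unit vector $v\in[0,\infty)^r$, with $v_I=0$.

\step2{For each $\epsilon>0$, there is a constant $c_\epsilon$, such that}
\begin{equation}\label{push}
\dist\bigl(\mu(y)+sv,\ \mu(\Gamma)\bigr)\le\epsilon s+c_\epsilon\quad\text{for all $y\in Y$ and $s\ge0$.}
\end{equation}
Fix $g=g_k$, with $\ell(g)/|\ell(g)|$ within $\epsilon/2$ of $v$. Choose $\gamma\in\Gamma$ with $y\in\gamma C$, and let $q$ be the integer part of $s/|\ell(g)|$. For a suitable $\delta\in E$, we have
$$\mu(\gamma\delta g^q)=\mu(\gamma)+q\,\ell(g)+o(q)+O(1),$$
uniformly in $\gamma$. In the coordinates of $D$, this follows from Lemma~\ref{generic}(1). In the other coordinates, it follows from \eqref{ell0} and the triangle inequality. This implies \eqref{push}.

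\step3{A contradiction.}
For $s\ge0$, define $F_J^s$ by replacing the $j$th component of $F_J$ with
$$u_j(h)-\bigl(\mu_j(y)+sv_j\bigr)e_j,\quad\text{for each $j\in J$.}$$
Since $v_I=0$, any zero of $F_J^s$ satisfies $\mu(h)=\mu(y)+sv$. In particular, $s\le|\mu(h)|$. So \eqref{push} provides $\gamma'\in\Gamma$, such that
$$|\mu(\gamma')-\mu(h)|\le\epsilon|\mu(h)|+c_\epsilon .$$
For sufficiently small $\epsilon$, Theorem~\ref{sharp} then bounds $|\mu(h)|$. This bounds $h$, $y$ and $s$. Therefore, the zeros of the homotopy $F_J^s$ lie in a compact set, and there are none when $s$ is large. This contradicts the fact that $\deg F_J=1$.
\end{proof}

\section{Disconnected groups}\label{DisconnSect}

Let $G^\circ=\Spin(4,4)$, and let $G$ and $H$ be as in Theorem~\ref{triality}. The space $G^\circ/H$ is a quadric in $\R^{4,4}$, on which $\operatorname{Sp}(1,1)$ acts properly and transitively, so it has a tessellation \cite{Kul}. Suppose $\Gamma$ is a crystallographic group for $G/H$. We will derive a contradiction.

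Passing to a subgroup of finite index, we may assume that $\Gamma$ is torsion free and contained in $G^\circ$. Then $\Gamma$ is a crystallographic group for each of the three spaces $G^\circ/\tau^kH\tau^{-k}$. Its cohomological dimension is $16-12=4$ \cite[Cor.~5.5]{Kb1}.

\subsection{The Cartan projection of $\Gamma$}

The Weyl chamber of $G^\circ$ is $\{\mu_1\ge\mu_2\ge\mu_3\ge|\mu_4|\}$. An element $g$ has singular values $e^{\pm\mu_i(g)}$ on $\R^{4,4}$. The diagram automorphisms permute the three simple roots
$$\alpha_1=\mu_1-\mu_2,\qquad\alpha_3=\mu_3-\mu_4,\qquad\alpha_4=\mu_3+\mu_4$$
arbitrarily, and $\mu(H)$ is the part of the chamber where $\alpha_3=\alpha_4$.

\begin{lem}\label{gaps}
After applying an automorphism of $G^\circ$ to $\Gamma$, there exist $c,c'>0$, such that
$$\mu_3(\gamma)-\mu_4(\gamma)\ge c|\gamma|-c'\quad\text{and}\quad\mu_4(\gamma)\ge c|\gamma|-c'\quad\text{for all $\gamma\in\Gamma$.}$$
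\end{lem}

\begin{proof}
Apply Theorem~\ref{sharp} to the three conjugates of $H$. For distinct $i,j\in\{1,3,4\}$, we find that $|(\alpha_i-\alpha_j)(\mu(\gamma))|$ grows at least linearly in $|\gamma|$. This difference changes by a bounded amount along an edge of the Cayley graph, and $\Gamma$ has only one end \cite[\S4.2]{IW}. So its sign is constant outside a finite set. After a diagram automorphism, we may therefore assume that $\alpha_4>\alpha_3>\alpha_1\ge0$ on almost all of $\mu(\Gamma)$. Then $\alpha_3\ge\alpha_3-\alpha_1$ and $2\mu_4=\alpha_4-\alpha_3$ grow linearly.
\end{proof}

Thus, the singular values of $\Gamma$ on $\R^{4,4}$ have uniform exponential gaps at the indices $3$, $4$ and~$5$. By the work of M.~Kapovich, B.~Leeb and J.~Porti \cite{KLP} (see also \cite{BPS, GW}), $\Gamma$ is word hyperbolic and Anosov at these indices. This means the following.
\begin{itemize}
\item There are continuous, equivariant maps $\xi^3\subset\xi^4\subset\xi^5$ from $\partial\Gamma$ to the Grassmannians of $\R^{4,4}$, with $\xi^k(x)\oplus\xi^{8-k}(y)=\R^{4,4}$ whenever $x\ne y$. They are limits of spans of singular directions, so $\xi^4$ is isotropic, and $\xi^5=(\xi^3)^\perp$.
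\item The group $\Gamma$ acts properly and cocompactly on the flow space $\{\,(x,y,t):x\ne y,\ t\in\R\,\}$. Fix a continuous, equivariant family of norms $|\cdot|_{x,y,t}$ on $\R^{4,4}$. For nonzero $z\in\xi^4(x)$ and $z'\in\xi^4(y)$, the ratio $|z|_{x,y,t}/|z'|_{x,y,t}$ is uniformly exponentially expanded as $t$ increases (for the appropriate orientation of the flow).
\end{itemize}

\subsection{An open subset of the null cone}

Let $\mathcal N$ be the cone of nonzero null vectors in $\R^{4,4}$. For $x\ne y$, define
$$L(x,y)=\xi^4(x)\cap\xi^5(y).$$
This is a null line, and
\begin{equation}\label{split}
\R^{4,4}=\xi^3(x)\oplus L(x,y)\oplus L(y,x)\oplus\xi^3(y).
\end{equation}
The two middle lines span the orthogonal complement of the other two summands, so they are dual to each other. Let
$$\Omega=\{\,(x,y,z):x\ne y,\ 0\ne z\in L(x,y)\,\}.$$

\begin{lem}\label{open}
The map $(x,y,z)\mapsto z$ is an injection of $\Omega$ into $\mathcal N$, and its image has nonempty interior.
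\end{lem}

\begin{proof}
Exactly two isotropic $4$-planes contain $\xi^3(y)$. One is $\xi^4(y)$; call the other $\zeta(y)$. The null line $L(x,y)$ lies in $\xi^3(y)^\perp$, but not in $\xi^4(y)$. So $\zeta(y)=\xi^3(y)\oplus L(x,y)$, for every $x\ne y$. From \eqref{split}, we see that $\zeta(x)\cap\zeta(y)=0$ whenever $x\ne y$. The same is true of $\xi^4$. Since $L(x,y)\subset\xi^4(x)\cap\zeta(y)$, the vector $z$ determines both $x$ and $y$.

Write $\R^{4,4}$ as the orthogonal sum of a negative-definite space and a positive-definite space, and fix a unit vector $e$ in the first. Each $\xi^4(x)$ contains exactly one vector $e+w(x)$, with $w(x)$ in the unit sphere $S^3$ of the second. The map $w\colon\partial\Gamma\to S^3$ is continuous and injective. By the formula of M.~Bestvina and G.~Mess \cite{BM}, the compact space $\partial\Gamma$ has dimension $4-1=3$. So its image has interior \cite[Thm.~IV.3]{HW}. Hence $\partial\Gamma$ contains two disjoint open $3$-balls. The part of $\Omega$ over their product is a $7$-manifold that injects continuously into the $7$-manifold $\mathcal N$. By invariance of domain, its image is open.
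\end{proof}

\begin{lem}\label{cocpct}
The action of $\Gamma$ on $\Omega$ is proper and cocompact.
\end{lem}

\begin{proof}
Let $z\in L(x,y)$ and $z'\in L(y,x)$ have inner product $1$. By cocompactness of the flow space, $|z|_{x,y,t}\,|z'|_{x,y,t}$ lies between two positive constants. So $|z|_{x,y,t}$ itself is uniformly exponentially expanded by the flow. Hence, the natural map
$$\{\,(x,y,t,z):z\in L(x,y),\ |z|_{x,y,t}=1\,\}\longrightarrow\Omega$$
is surjective and proper. It is also equivariant. Its domain is a double cover of the flow space, on which $\Gamma$ acts properly and cocompactly.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{triality}]
The cone $\mathcal N$ has a smooth, positive, $G^\circ$-invariant measure $\nu$, and $\nu(2S)=2^6\,\nu(S)$ for every Borel set $S$. Identify $\Omega$ with a Borel subset of $\mathcal N$, by Lemma~\ref{open}. By Lemma~\ref{cocpct}, there is a relatively compact Borel fundamental domain $\mathcal F$ for $\Gamma$ in $\Omega$. So $\nu(\mathcal F)<\infty$. Multiplication by $2$ preserves $\Omega$ and commutes with $\Gamma$, so $2\mathcal F$ is also a fundamental domain. Therefore
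$$\nu(\mathcal F)=\nu(2\mathcal F)=2^6\,\nu(\mathcal F).$$
Hence $\nu(\mathcal F)=0$, so $\nu(\Omega)=0$. This contradicts Lemma~\ref{open}.
\end{proof}

\begin{rem}
Li and Riestenberg \cite{LR} also combine sharpness with Anosov representations in $\SO(4,4)$, in their proof that the space form $\mathbf H^{4,2}$ has no tessellation. Their contradiction comes from Stokes' Theorem on a spacelike submanifold. The final step above is instead the familiar observation that a compact manifold cannot carry a flow that uniformly expands a volume form.
\end{rem}

\begin{thebibliography}{KMT}

\bibitem[AMS]{AMS} H.~Abels, G.~A.~Margulis and G.~A.~Soifer, Semigroups containing proximal linear maps, \emph{Israel J. Math.} 91 (1995) 1--30.

\bibitem[Ben]{Ben} Y.~Benoist, Actions propres sur les espaces homog\`enes r\'eductifs, \emph{Ann. Math.} 144 (1996) 315--347.

\bibitem[BM]{BM} M.~Bestvina and G.~Mess, The boundary of negatively curved groups, \emph{J. Amer. Math. Soc.} 4 (1991) 469--481.

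\bibitem[BPS]{BPS} J.~Bochi, R.~Potrie and A.~Sambarino, Anosov representations and dominated splittings, \emph{J. Eur. Math. Soc.} 21 (2019) 3343--3414.

\bibitem[Bor]{Bor} A.~Borel, Compact Clifford--Klein forms of symmetric spaces, \emph{Topology} 2 (1963) 111--122.

\bibitem[GW]{GW} O.~Guichard and A.~Wienhard, Anosov representations: domains of discontinuity and applications, \emph{Invent. Math.} 190 (2012) 357--438.

\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension Theory,} Princeton U.\ Press, Princeton, 1941.

\bibitem[IW]{IW} A.~Iozzi and D.~Witte, Tessellations of homogeneous spaces of classical groups of real rank two, arXiv:math/0102191.

\bibitem[KLP]{KLP} M.~Kapovich, B.~Leeb and J.~Porti, A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings, \emph{Geom. Topol.} 22 (2018) 3827--3923.

\bibitem[Kas]{Kas} F.~Kassel, Proper actions on corank-one reductive homogeneous spaces, \emph{J. Lie Theory} 18 (2008) 961--978.

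\bibitem[KMT]{KMT} F.~Kassel, Y.~Morita and N.~Tholozan, Compact quotients of homogeneous spaces and homotopy theory of sphere bundles, arXiv:2601.05857.

\bibitem[KT]{KT} F.~Kassel and N.~Tholozan, Sharpness of proper and cocompact actions on reductive homogeneous spaces, arXiv:2410.08179.

\bibitem[Kb1]{Kb1} T.~Kobayashi, Proper action on a homogeneous space of reductive type, \emph{Math. Ann.} 285 (1989) 249--263.

\bibitem[Kb2]{Kb2} T.~Kobayashi, On discontinuous groups acting on homogeneous spaces with non-compact isotropy subgroups, \emph{J. Geom. Phys.} 12 (1993) 133--144.

\bibitem[Kb3]{Kb3} T.~Kobayashi, Criterion for proper actions on homogeneous spaces of reductive groups, \emph{J. Lie Theory} 6 (1996) 147--163.

\bibitem[Kb4]{Kb4} T.~Kobayashi, Discontinuous groups for non-Riemannian homogeneous spaces, in: \emph{Mathematics Unlimited---2001 and Beyond,} Springer, New York, 2001, pp.~723--747.

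\bibitem[Kul]{Kul} R.~Kulkarni, Proper actions and pseudo-Riemannian space forms, \emph{Adv. Math.} 40 (1981) 10--51.

\bibitem[KR]{KR} R.~Kulkarni and F.~Raymond, $3$-dimensional Lorentz space-forms and Seifert fiber spaces, \emph{J. Diff. Geom.} 21 (1985) 231--268.

\bibitem[LR]{LR} K.~Li and J.~M.~Riestenberg, Non-existence of compact quotients of $\mathbf H^{4,2}$, arXiv:2612.23241.

\bibitem[Neu]{Neu} B.~H.~Neumann, Groups covered by permutable subsets, \emph{J. London Math. Soc.} 29 (1954) 236--248.

\bibitem[OW]{OW} H.~Oh and D.~Witte, Compact Clifford--Klein forms of homogeneous spaces of $\SO(2,n)$, arXiv:math/9902050.

\bibitem[Rag]{Rag} M.~S.~Raghunathan, \emph{Discrete Subgroups of Lie Groups,} Springer, New York, 1972.

\bibitem[Tho]{Tho} N.~Tholozan, Volume and non-existence of compact Clifford--Klein forms, arXiv:1511.09448.

\end{thebibliography}
\end{document}
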